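\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Higher order moments in strong norms]{Higher order moments in strong norms for SPDE with critical nonlinearities}
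\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study SPDEs whose quadratic nonlinearity conserves the energy and is critical with respect to it. The main example is the two-dimensional Navier--Stokes system in a bounded domain with the no-slip condition. For this system we prove that the $H^1$-norm of the solution has finite moments of every order, for additive noise and for multiplicative noise that grows like $\|u\|_{L^2}^\rho$ with $\rho<\frac12$. No smallness of the noise or the data is needed. Earlier estimates gave logarithmic moments. The proof uses a family of Hilbert norms in which the nonlinearity is uniformly small. These norms also reduce the classical bound $\exp(CG^4)$ for the $H^1$-radius of the deterministic attractor to $\exp(CG)$, and they give global well-posedness for logarithmically supercritical SPDEs. An example shows that the exponents in the abstract theorem are optimal.
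\end{abstract}

\maketitle

\section{Introduction}

This paper is about moments, in norms stronger than the energy, of solutions to stochastic partial differential equations (SPDEs) of the form
\begin{equation}\label{eq:spde}
\dd u=\big[-Lu+F(t,u,u)+f(t,u)\big]\dd t+B(t,u)\dd W,\qquad u(0)=u_0 .
\end{equation}
The operator $L$ is positive and self-adjoint on a Hilbert space $H$, the process $W$ is a cylindrical Brownian motion, and $F$ is bilinear with $\langle F(t,u,v),v\rangle=0$. The case to keep in mind is the Navier--Stokes system in a bounded planar domain with the no-slip boundary condition.

The variational approach of Pardoux \cite{Pardoux} and Krylov and Rozovskii \cite{KR}, in its locally monotone form \cite{CM,LR}, gives a unique global solution of that system. It controls the energy norm
\[
\cN_0=\sup_{t\le T}\|u(t)\|_{H}+\|u\|_{L^2(0,T;V)},\qquad V=D(L^{1/2}).
\]
Gnann, Hoogendijk and Veraar \cite{GHV} found a $p$-dependent coercivity condition that yields $\E\,\cN_0^p<\infty$. They also point out what stands in the way of stronger norms: the Navier--Stokes nonlinearity is \emph{critical} for the energy, so that the usual bootstrap does not start. A well-posedness theory for critical nonlinearities is developed in \cite{AV}.

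On the torus the enstrophy identity removes this difficulty, and moments of all Sobolev norms are available \cite{KS}. With the no-slip condition that identity fails, since the wall produces vorticity. The classical substitute is
\[
\frac{\dd}{\dd t}\|u\|_V^2\le C\|u\|_H^2\|u\|_V^2\cdot\|u\|_V^2+\dots,
\]
and Gronwall's lemma costs a factor $\exp(C\cN_0^4)$. For additive noise one can only count on a Gaussian tail for $\cN_0$, which does not make this factor integrable. Accordingly, Glatt-Holtz and Ziane \cite{GZ} constructed global $V$-valued solutions without moment bounds. Kukavica and Vicol \cite{KV} obtained moments of logarithmic type, and Kukavica, U\u{g}urlu and Ziane \cite{KUZ} reached $\E\sup_{t\le T}\log(1+\|u(t)\|_V^2)<\infty$. The lack of polynomial moments is also the reason for the stopping times in the numerical analysis of \cite{BP}. As far as we know, it has remained open whether
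\begin{equation}\label{eq:question}
\E\sup_{t\le T}\|u(t)\|_V^2<\infty ,
\end{equation}
even for smooth additive noise of arbitrary intensity.

We prove \eqref{eq:question}, and the same for every power, when the noise grows at most like $\|u\|_H^\rho$ with $\rho<\frac12$. In fact our main result (Theorem~\ref{thm:main}) gives the tail bound
\begin{equation}\label{eq:tailintro}
\P\Big(\sup_{t\le T}\|u(t)\|_V>\lambda\Big)\le C\exp\big(-c(\log\lambda)^{2-2\rho}\big),\qquad 0\le\rho<1 .
\end{equation}

The new ingredient is a family of Hilbert norms. Let $P_j$ be the spectral projection of $L$ onto $[4^j,4^{j+1})$, fix a small $\sigma>0$, and for a large integer $\ell$ put
\[
M=\sum_{j\ge0}r_j^{-2}P_j,\qquad
r_j\asymp\begin{cases}1+\ell-j,&j\le\ell,\\ 2^{-\sigma(j-\ell)},&j\ge \ell.\end{cases}
\]
If the decrements of $(r_j)$ are small enough, then for all $\ell$ and $v$
\begin{equation}\label{eq:keyintro}
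|\langle F(v,v),Mv\rangle|\le\tfrac14\,\|M^{1/2}v\|_H\,\|M^{1/2}v\|_V^2 .
\end{equation}
Inside the ellipsoid $\|M^{1/2}v\|_H\le1$ the equation therefore behaves like a small data problem. A smooth function of $H$-norm $R$ belongs to this ellipsoid once $\ell$ is of order $R$, and the ellipsoid has radius $C2^{\sigma\ell}$ in the subcritical space $D(L^{\sigma/2})$. In effect, the factor $\exp(C\cN_0^4)$ is replaced by $\exp(C\cN_0)$, and a Gaussian tail makes every power of this integrable.

Example~\ref{ex:opt} shows that the exponent in \eqref{eq:tailintro}, and hence the threshold $\rho=\frac12$, is optimal in the abstract class. We do not decide whether \eqref{eq:question} holds for the Navier--Stokes system itself when the noise grows linearly. By the example, energy conservation and Ladyzhenskaya's inequality alone cannot prove it.

The argument tolerates a logarithmic loss in the estimate for $F$. It thus gives global well-posedness slightly beyond the critical case, again in an optimal range.

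Section~\ref{sec:appl} contains applications to the stochastic Navier--Stokes equations and their invariant measures, to the deterministic attractor, to other hydrodynamical systems, and to hyperdissipative equations in three dimensions.

\section{Setting and main result}\label{sec:main}

Let $H$ and $U$ be real separable Hilbert spaces and let $L\ge1$ be self-adjoint on $H$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $H$. For $s\in\R$ let $H^s$ be the associated scale of spaces, with norms $\|v\|_s=\|L^{s/2}v\|$, and let $V=H^1$ and $V^*=H^{-1}$. The pairing of $V^*$ and $V$ is $\langle\cdot,\cdot\rangle$. Put
\[
P_j=\one_{[4^j,4^{j+1})}(L),\qquad \Pi_n=P_0+\dots+P_n .
\]
The process $W$ is a $U$-cylindrical Brownian motion for a complete filtration $(\F_t)_{t\ge0}$. Hilbert--Schmidt operators are denoted by $\cL_2$ and bounded operators by $\cL$. We fix $T<\infty$ and measure the size of a path by
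\[
\cN_s(u;I)=\sup_{t\in I}\|u(t)\|_s+\Big(\int_I\|u(t)\|_{1+s}^2\dd t\Big)^{1/2},\qquad \cN_s(u)=\cN_s(u;[0,T]).
\]

\subsection{Assumptions}

\begin{assumptions}\label{ass:main}
The maps $F(t,\omega):V\times V\to V^*$, $f(t,\omega):H\to H$ and $B(t,\omega):H\to\cL_2(U,H)$ are progressively measurable, and $F(t,\omega)$ is bounded and bilinear. There are constants
\[
\sigma\in(0,\tfrac14],\qquad \kappa\ge0,\qquad \rho\in[0,1],\qquad K\ge1
\]
such that the following hold for all $(t,\omega)$, which we drop from the notation.
\begin{enumerate}[\rm(H1)]
\item (Conservation of energy) For $u,v\in V$ one has $\langle F(u,v),v\rangle=0$.
\item (Criticality up to a logarithm) For $u\in P_iH$, $v\in P_jH$ and $w\in P_kH$,
\[
|\langle F(u,v),w\rangle|\le K\big(1+\max\{i,j,k\}\big)^\kappa\,2^{\frac i2+j+\frac k2}\,\|u\|\,\|v\|\,\|w\| .
\]
\item (Lipschitz continuity) One has $\|f(0)\|\le K$, and for $u,v\in H$
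\[
\|f(u)-f(v)\|+\|B(u)-B(v)\|_{\cL_2(U,H)}\le K\|u-v\| .
\]
\item (Growth of the noise) For $v\in V$,
\[
\|B(v)\|_{\cL(U,H)}\le K(1+\|v\|^\rho),\qquad
\|B(v)\|_{\cL_2(U,H^\sigma)}^2\le K(1+\|v\|)(1+\|v\|_1).
\]
\end{enumerate}
For estimates in $V$ we use one more condition.
\begin{enumerate}[\rm(H5)]
\item[\rm(H5)] (Regularity) There is a $\beta\in(0,1)$ such that for $v\in H^2$ and $w\in V$
\[
\|F(v,v)\|\le K\|v\|_\sigma^{1+\beta}\|v\|_2^{1-\beta},\qquad \|B(w)\|_{\cL_2(U,V)}\le K(1+\|w\|_1).
\]
\end{enumerate}
\end{assumptions}

The critical case is $\kappa=0$. In that case (H2) follows from the inequality of Ladyzhenskaya type
\begin{equation}\label{eq:lady}
|\langle F(u,v),w\rangle|\le C\,\|u\|^{1/2}\|u\|_1^{1/2}\,\|v\|_1\,\|w\|^{1/2}\|w\|_1^{1/2}.
\end{equation}
The embedding $V\hookrightarrow H$ is not assumed to be compact.

\begin{definition}\label{def:sol}
A \emph{solution} of \eqref{eq:spde} is an adapted process $u$ whose paths lie a.s.\ in $C([0,T];H^\sigma)\cap L^2(0,T;H^{1+\sigma})$ and which satisfies the integrated form of \eqref{eq:spde} in $V^*$ a.s., for all $t\le T$.
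\end{definition}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Suppose that {\rm(H1)--(H4)} hold with $\kappa\le1$. Let $s=\sigma$, or let $s=1$ and assume {\rm(H5)} as well. Let $u_0:\Omega\to H^s$ be $\F_0$-measurable.
\begin{enumerate}[\rm(1)]
\item Equation \eqref{eq:spde} has a unique solution $u$. Its paths lie a.s.\ in $C([0,T];H^s)\cap L^2(0,T;H^{1+s})$.
\item Let $\kappa<1$ and $\rho<1$, and put
\[
\gamma=2(1-\kappa)(1-\rho).
\]
There are $C\ge1$ and $c>0$, depending only on $T$ and the constants in the assumptions, such that with
\[
\Xi(u_0)=(2+\|u_0\|_s)^C\exp\big(C\|u_0\|^{1/(1-\kappa)}\big)
\]
one has, for all $\lambda\ge2$,
\begin{equation}\label{eq:tail}
\P\big(\cN_s(u)>\lambda\ge\Xi(u_0)\big)\le2\exp\big(-c(\log\lambda)^\gamma\big).
\end{equation}
\item If $\gamma>1$, then for every $p\in(0,\infty)$ there is a $C_p$, independent of $u_0$, such that
\begin{equation}\label{eq:moments}
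\E\Big[\sup_{t\le T}\|u(t)\|_s+\Big(\int_0^T\|u(t)\|_{1+s}^2\dd t\Big)^{1/2}\Big]^p\le\E\,\Xi(u_0)^p+C_p .
\end{equation}
\end{enumerate}
\end{theorem}

Section~\ref{sec:proof} is devoted to the proof. For deterministic $u_0$, all moments are finite as soon as $(1-\kappa)(1-\rho)>\frac12$. The next example shows that this condition, the condition $\kappa\le1$, and the exponents in \eqref{eq:tail} cannot be improved. It passes the whole energy from one scale to the next, as in the construction of Tao \cite{Tao16}. It is much simpler than that construction because $F$ may depend on $(t,\omega)$.

\begin{example}[Optimality]\label{ex:opt}
Let $(e_j)_{j\ge0}$ be an orthonormal basis with $Le_j=4^je_j$, and write $v_j=(v,e_j)$ and $x_j(t)=(u(t),e_j)$. Take $U=\R$, $f=0$, $u_0=0$, $T=3$ and
\[
B(t,v)=\one_{\{t<1\}}(1+v_0^2)^{\rho/2}e_0 .
\]
For $t<1$ let $F=0$, so that only $x_0$ moves.

We first bound the tail of $x_0(1)$ from below. Let $\psi(x)=\int_0^x(1+z^2)^{-\rho/2}\dd z$ and $Y=\psi(x_0)$. It\^o's formula gives $\dd Y=b\dd t+\dd W$ with $b\ge-1-Y^+$. For $a\ge2$, the event $\{\sup_{t\le1}|W(t)-at|\le1\}$ has probability at least $ce^{-a^2/2}$ by the Cameron--Martin formula. On this event $z(t)=Y(t)-W(t)+at$ satisfies $z'\ge a-2-z^+$, and so $Y(1)\ge a/2-2$. Hence
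\begin{equation}\label{eq:lower}
\P(x_0(1)\ge R)\ge c\exp\big(-C\psi(R)^2\big),\qquad R\ge1 .
\end{equation}

Put $g_j=(1+j)^\kappa$. Let $n\in\{0,1,\dots,\infty\}$ be the largest value with $x_0(1)\ge3+4\pi\sum_{j<n}g_j^{-1}$, and let $n=0$ if there is none. Starting at $t_0=1$ we perform $n$ steps, and afterwards we set $F=0$. In step $j$ we use
\[
F(v,w)=4^jg_j\,(v_j+v_{j+1})\,(w_je_{j+1}-w_{j+1}e_j)
\]
from time $t_j$ until the first time $t_{j+1}$ at which $x_j$ vanishes. These times are functions of $x_0(1)$, so $F$ is progressively measurable. Conditions (H1)--(H5) hold, with any $\beta<\sigma/(2-\sigma)$.

During step $j$ write $(x_j,x_{j+1})=r(\cos\phi,\sin\phi)$. In the time variable $4^jt$, as long as $r\ge3$ and $0\le\phi\le\pi/2$,
\[
r'\ge-4r,\qquad \phi'=g_jr(\cos\phi+\sin\phi)-3\sin\phi\cos\phi\ge\tfrac12g_jr .
\]
So the step lasts at most $4^{-j}\pi/3$ and lowers $r$ by at most $4\pi/g_j$. By induction, for every finite $j\le n$ with $j\geq1$ we have $t_j<1+4\pi/9<3$ and $u(t_j)=re_j$ with $r\ge3$. In particular $\|u(t_j)\|_\sigma\ge2^{\sigma j}$. We draw three conclusions.
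\begin{itemize}
\item If $\kappa,\rho<1$, then \eqref{eq:lower} gives $\P(\cN_\sigma(u)\ge2^{\sigma j})\ge c\exp(-Cj^\gamma)$, which matches \eqref{eq:tail}. High moments are infinite if $\gamma=1$. All moments are infinite if $\gamma<1$, and also if $\kappa\le 1$ and $\max\{\kappa,\rho\}=1$.
\item If $\kappa>1$, then $n=\infty$ with positive probability, and there is no solution on $[0,3]$. Here we use that the proof of uniqueness below works for every $\kappa$ and up to stopping times.
\item If $\kappa<1$ and the steps start at time zero from $u_0=Re_0$ with $B=0$, then $\cN_\sigma(u)\ge\exp(cR^{1/(1-\kappa)})$ for large $R$. This matches $\Xi$.
\end{itemize}
\end{example}

\begin{remark}\label{rem:comparison}
The coercivity condition of \cite{GHV} contains the term $(p-2)\|B(v)^*v\|_U^2/\|v\|^2$. On the boundary of our ellipsoid, the estimates \eqref{eq:energy} and \eqref{eq:bracket} below amount to this condition for the norm $\|M^{1/2}\cdot\|$, with $p$ growing with $\ell$. As in \cite{GHV}, the order of the moments is decided by the adjoint of $B$. This is why the first bound in (H4) involves only the operator norm. Gradient noise is allowed in \cite{GHV} but is not treated here.

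The closest deterministic work known to us is that of Barbato, Morandin and Romito \cite{BMR}. They improve on Gronwall's lemma for a slightly supercritical Navier--Stokes system on the torus by a recursive analysis of the energy flux through dyadic shells. The locality of this flux is a well-known principle, see \cite{CCFS}. Slowly varying dyadic weights occur in Tao's frequency envelopes \cite{Tao01}. A one-parameter family of invariant sets for a critical equation was used by Kiselev, Nazarov and Volberg \cite{KNV}, in the form of moduli of continuity. What we add is the inequality \eqref{eq:keyintro}. It concerns a quadratic form in $v$, so it combines with It\^o's formula, and it needs only the spectral theorem, so it is insensitive to boundary conditions.
\end{remark}

\section{Proof of the main result}\label{sec:proof}

Constants $C,c$ may change from line to line. They never depend on the integers $\ell$ and $n$ introduced below.

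We use two standard facts. The first is the It\^o formula in a Gelfand triple $(V_0,H_0,V_0^*)$ of Hilbert spaces \cite[Theorem~4.2.5]{LR}, combined with localization. It applies to an It\^o process with initial value in $H_0$, paths in $L^2(0,T;V_0)$, drift in $L^2(0,T;V_0^*)$ and diffusion coefficient in $L^2(0,T;\cL_2(U,H_0))$. Such a process is continuous in $H_0$, and the usual formula holds for its squared norm. The second fact is that a continuous local martingale $Z$ with $Z(0)=0$ satisfies
\begin{equation}\label{eq:expmart}
\P\Big(\sup_{t\ge0}\big(Z(t)-\tfrac a2\langle Z\rangle(t)\big)\ge y\Big)\le e^{-ay},\qquad a,y>0 .
\end{equation}

We begin by recording that $F$ is subcritical on $H^\sigma$.

\begin{lemma}\label{lem:sub}
Suppose that {\rm(H1)} and {\rm(H2)} hold, with any $\kappa\ge0$. Then $F:V\times V\to V^*$ is bounded uniformly in $(t,\omega)$, and for $v\in H^{1+\sigma}$ and $w\in V$
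\begin{align}
\|F(v,v)\|_{\sigma-1}&\le C\|v\|_\sigma\|v\|_{1+\sigma},\label{eq:sub1}\\
|\langle F(w,v),w\rangle|&\le\tfrac14\|w\|_1^2+C(1+\|v\|_\sigma^2)\|v\|_{1+\sigma}^2\|w\|^2 .\label{eq:sub2}
\end{align}
\end{lemma}

\begin{proof}
Let $\delta=\sigma/3$ and $\vartheta\in[0,\frac12]$. By (H1), the form $\langle F(u,v),w\rangle$ is antisymmetric in $(v,w)$. So (H2) also holds with $j$ and $k$ exchanged, and hence with the factor $2^{i/2+(1/2+\vartheta)j+(1-\vartheta)k}$. Since $(1+\max\{i,j,k\})^\kappa\le C2^{\delta(i+j+k)/2}$, summation over $i,j,k$ yields
\[
|\langle F(u,v),w\rangle|\le C\|u\|_{\frac12+\delta}\,\|v\|_{\frac12+\vartheta+\delta}\,\|w\|_{1-\vartheta+\delta}.
\]
The choice $\vartheta=\frac14$ gives the first assertion. The choice $\vartheta=4\delta$ gives \eqref{eq:sub1}, because $\|v\|_{1/2+\delta}\|v\|_{1/2+5\delta}\le\|v\|_\sigma\|v\|_{1+\sigma}$ by interpolation. For $\vartheta=\frac12$, interpolation bounds the left-hand side of \eqref{eq:sub2} by
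\[
C\|w\|_1^{1+2\delta}\,\big(\|w\|\,\|v\|_{1+\sigma}\big)^{1-2\delta}\,\|v\|_\sigma^{2\delta},
\]
and Young's inequality finishes the proof.
\end{proof}

From now on $\kappa\le1$. For an integer $\ell\ge4$ and $\varepsilon\in(0,1]$ define
\[
h_j=\big(1+\min\{j,\ell\}\big)^{-\kappa}\,2^{-\sigma(j-\ell)^+},\qquad
r_j=\varepsilon\sum_{i\ge j}h_i,\qquad
\Gamma=\sum_{j=0}^\ell(1+j)^{-\kappa},
\]
and
\[
M=\sum_{j\ge0}r_j^{-2}P_j,\qquad \cE(v)=\|M^{1/2}v\|^2,\qquad \cD(v)=\|M^{1/2}v\|_1^2\ge\cE(v).
\]
The sequence $(r_j)$ decreases, and $\Gamma\to\infty$ as $\ell\to\infty$. From the definition we see that $(1+j)^\kappa h_j\le C_\sigma$ and $h_j\le(1+m)2^{\sigma m}h_{j+m}$ for $j,m\ge0$. Summing these bounds gives
\begin{equation}\label{eq:r}
(1+j+m)^\kappa(r_j-r_{j+m})\le C_\sigma\varepsilon(1+m)^2,\qquad
r_j\le(1+m)2^{\sigma m}\,r_{j+m}.
\end{equation}

\begin{proposition}\label{prop:flux}
There is an $\varepsilon\in(0,1]$, depending only on $\sigma$ and the constant $K$ in {\rm(H2)}, such that for all $\ell\ge4$, $n\ge0$ and $v\in\Pi_nH$
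\[
|\langle F(v,v),Mv\rangle|\le\tfrac14\,\cE(v)^{1/2}\,\cD(v).
\]
\end{proposition}

\begin{proof}
Let $a_j=\|P_jv\|$ and $d_j=2^ja_j/r_j$. Then $a_j\le r_j\cE(v)^{1/2}$ and $\sum_jd_j^2\le\cD(v)$. By antisymmetry,
\begin{equation}\label{eq:triple}
\langle F(v,v),Mv\rangle=\sum_i\sum_{j<k}\big(r_k^{-2}-r_j^{-2}\big)\langle F(P_iv,P_jv),P_kv\rangle .
\end{equation}
Fix one term. Let $i_1\le i_2\le i_3$ be the indices $i,j,k$ in increasing order, and let $m=i_3-i_1$. Since $j<k$ we have $j\le i_2$, and therefore
\[
\tfrac i2+j+\tfrac k2\le\tfrac{i_1}2+i_2+\tfrac{i_3}2=i_2+i_3-\tfrac m2 .
\]
Moreover,
\[
0\le r_k^{-2}-r_j^{-2}\le r_{i_3}^{-2}-r_{i_1}^{-2}\le\frac{2(r_{i_1}-r_{i_3})}{r_{i_1}r_{i_3}^2}.
\]
By (H2) and \eqref{eq:r}, the absolute value of the term is at most
\begin{align*}
&2K(1+i_3)^\kappa(r_{i_1}-r_{i_3})\;2^{-m/2}\;\frac{a_{i_1}}{r_{i_1}}\;\frac{r_{i_2}}{r_{i_3}}\;d_{i_2}d_{i_3}\\
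&\qquad\le2KC_\sigma\varepsilon\,(1+m)^3\,2^{-m/4}\,\cE(v)^{1/2}\,d_{i_2}d_{i_3},
\end{align*}
where we used $\sigma\le\frac14$. Each triple $(i_1,i_2,i_3)$ arises from at most six terms. For fixed $m$, the difference $i_3-i_2$ takes $1+m$ values, so the Cauchy--Schwarz inequality gives $\sum d_{i_2}d_{i_3}\le(1+m)\cD(v)$. Thus \eqref{eq:triple} is bounded in absolute value by
\[
12KC_\sigma\varepsilon\sum_{m\ge0}(1+m)^42^{-m/4}\cdot\cE(v)^{1/2}\cD(v),
\]
and it remains to take $\varepsilon$ small.
\end{proof}

We fix this $\varepsilon$ and compare $\cE$ and $\cD$ with the standard norms. Put $\ell'=\ell/2$ if $\kappa<1$, and $\ell'=\sqrt\ell$ if $\kappa=1$.

\begin{lemma}\label{lem:norms}
For all $\ell\ge4$ and $v\in H$,
\begin{gather}
\|v\|\le C\Gamma\,\cE(v)^{1/2},\qquad \|v\|_1\le C\Gamma\,\cD(v)^{1/2},\label{eq:n1}\\
\|v\|_\sigma\le C2^{\sigma\ell}\cE(v)^{1/2},\qquad \|v\|_{1+\sigma}\le C2^{\sigma\ell}\cD(v)^{1/2},\label{eq:n2}\\
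\cE(v)^{1/2}\le C\big(\Gamma^{-1}\|v\|+2^{-\sigma\ell'/2}\|v\|_\sigma\big)\le C\Gamma^{-1}\|v\|_\sigma,\label{eq:n3}\\
\|Mv\|\le C\Gamma^{-1}\cD(v)^{1/2}.\label{eq:n4}
\end{gather}
\end{lemma}

\begin{proof}
We have $r_j\le r_0\le C\Gamma$ and $r_j\le\sum_{i\ge j}2^{\sigma(\ell-i)}\le C2^{\sigma(\ell-j)}$. This gives \eqref{eq:n1} and \eqref{eq:n2}.

If $j\le\ell'$, then $r_j\ge\varepsilon\sum_{\ell'\le i\le\ell}(1+i)^{-\kappa}\ge c\Gamma$. If $j>\ell'$, then
\[
r_j^{-1}\le(\varepsilon h_j)^{-1}\le C\ell\,2^{\sigma(j-\ell')}\le C2^{-\sigma\ell'/2}\,2^{\sigma j}.
\]
Together with $2^{-\sigma\ell'/2}\le C\Gamma^{-1}$, this gives \eqref{eq:n3}. Finally, \eqref{eq:n4} follows by applying \eqref{eq:n3} to $M^{1/2}v$.
\end{proof}

Let $u^n$ be the solution in $\Pi_nH$ of
\begin{equation}\label{eq:galerkin}
\dd u^n=\big[-Lu^n+\Pi_nF(u^n,u^n)+\Pi_nf(u^n)\big]\dd t+\Pi_nB(u^n)\dd W,\qquad u^n(0)=\Pi_nu_0 .
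\end{equation}
On $\Pi_nH$ all the norms $\|\cdot\|_s$ are equivalent and the coefficients are locally Lipschitz. By (H1), (H3) and (H4) the solution does not explode. The core of the proof is the following a priori estimate.

\begin{theorem}\label{thm:apriori}
Suppose that {\rm(H1)--(H4)} hold with $\kappa\le1$, and let $u_0:\Omega\to H^\sigma$ be $\F_0$-measurable. There are $C_1,c_1>0$, independent of $u_0$, such that for all $n\ge0$ and $\ell\ge4$
\begin{gather}
\P\big(\cN_\sigma(u^n)>C_12^{\sigma\ell}\,\big|\,\F_0\big)\le C_1\big(\cE(u_0)+\Gamma^{-2}\big),\label{eq:ap1}\\
\P\big(\cN_\sigma(u^n)>C_12^{\sigma\ell},\ \cE(u_0)+\Gamma^{-2}\le c_1\big)\le\exp\big(-c_1\Gamma^{2-2\rho}\big).\label{eq:ap2}
\end{gather}
\end{theorem}

\begin{proof}
Write $v=u^n$, $\cE=\cE(v(t))$ and $\cD=\cD(v(t))$, and let $\tau=\inf\{t:\cE\ge1\}$. Note that $\cE(v(0))\le\cE(u_0)$. By \eqref{eq:n2}, for a suitable $C_1$ we have $\cN_\sigma(v)\le C_12^{\sigma\ell}$ on the event
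\[
\Omega_\ell=\Big\{\tau>T,\ \int_0^T\cD\dd t\le1\Big\}.
\]
So it suffices to estimate the probability of the complement of $\Omega_\ell$.

\smallskip
\textit{Step 1: The energy inequality inside the ellipsoid.}
It\^o's formula gives
\[
\dd\cE=\Big[-2\cD+2\langle F(v,v),Mv\rangle+2(f(v),Mv)+\|M^{1/2}\Pi_nB(v)\|_{\cL_2(U,H)}^2\Big]\dd t+\dd Z,
\]
where $Z$ is a continuous local martingale with $\dd\langle Z\rangle=4\|B(v)^*Mv\|_U^2\dd t$. Let $t<\tau$. By Proposition~\ref{prop:flux}, $2|\langle F(v,v),Mv\rangle|\le\frac12\cD$. By (H3), \eqref{eq:n1} and \eqref{eq:n4},
\[
2|(f(v),Mv)|\le C\Gamma^{-1}(1+\|v\|)\cD^{1/2}\le C(\Gamma^{-1}+\cE^{1/2})\cD^{1/2}.
\]
By \eqref{eq:n3}, (H4) and \eqref{eq:n1},
\[
\|M^{1/2}\Pi_nB(v)\|_{\cL_2(U,H)}^2\le C\Gamma^{-2}(1+\|v\|)(1+\|v\|_1)\le C(\Gamma^{-1}+\cE^{1/2})(\Gamma^{-1}+\cD^{1/2}).
\]
Young's inequality now shows that on $[0,\tau)$
\begin{equation}\label{eq:energy}
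\dd\cE\le\big[-\cD+C_0(\cE+\Gamma^{-2})\big]\dd t+\dd Z .
\end{equation}
On this interval $\|v\|\le C\Gamma$ by \eqref{eq:n1}. Hence (H4) and \eqref{eq:n4} give
\begin{equation}\label{eq:bracket}
\dd\langle Z\rangle\le C_0\Gamma^{2\rho-2}\,\cD\dd t,
\end{equation}
after enlarging $C_0$.

\smallskip
\textit{Step 2: Proof of \eqref{eq:ap1}.}
By \eqref{eq:energy}, the process
\[
e^{-C_0t}(\cE+\Gamma^{-2})+\int_0^te^{-C_0t'}\cD\dd t',
\]
stopped at $\tau$, is a nonnegative local supermartingale. Outside $\Omega_\ell$ it reaches the level $e^{-C_0T}$ by time $T$. The maximal inequality gives \eqref{eq:ap1}, after enlarging $C_1$.

\smallskip
\textit{Step 3: Proof of \eqref{eq:ap2}.}
Let $y=\frac14e^{-C_0T}$. Apply \eqref{eq:expmart} to $Z$ stopped at $\tau$, with $a=\Gamma^{2-2\rho}/C_0$. By \eqref{eq:bracket}, outside an event of probability at most $e^{-ay}$ we have
\[
Z(t)\le y+\frac12\int_0^t\cD\dd t'\qquad\text{for all }t\le\tau\wedge T .
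\]
Then \eqref{eq:energy} shows that $Y(t)=\cE+\Gamma^{-2}+\frac12\int_0^t\cD\dd t'$ satisfies $Y(t)\le Y(0)+y+C_0\int_0^tY\dd t'$ for these $t$. If $Y(0)\le y$, Gronwall's lemma gives $Y\le\frac12$ on $[0,\tau\wedge T]$. This forces $\tau>T$ and $\int_0^T\cD\dd t\le1$, so $\Omega_\ell$ occurs. We obtain \eqref{eq:ap2} with $c_1=\min\{y,y/C_0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{Step 1: Convergence of the approximations and uniqueness.}
By \eqref{eq:n3}, the right-hand side of \eqref{eq:ap1} tends to zero a.s.\ as $\ell\to\infty$. Hence the variables $\cN_\sigma(u^n)$ are bounded in probability, uniformly in $n$.

We regard \eqref{eq:galerkin} as equation \eqref{eq:spde} with the additional drift and diffusion terms
\[
R_n=(\Pi_n-1)\big[F(u^n,u^n)+f(u^n)\big],\qquad S_n=(\Pi_n-1)B(u^n).
\]
By \eqref{eq:sub1}, (H3) and (H4),
\[
\eta_n:=\|R_n\|_{-1}^2+\|S_n\|_{\cL_2(U,H)}^2\le C4^{-\sigma n}(1+\|u^n\|_\sigma^2)(1+\|u^n\|_{1+\sigma}^2).
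\]
Let $n'\ge n$ and $w=u^{n'}-u^n$. By (H1),
\[
\langle F(u^{n'},u^{n'})-F(u^n,u^n),w\rangle=\langle F(w,u^n),w\rangle .
\]
It\^o's formula, \eqref{eq:sub2} and (H3) therefore give
\begin{equation}\label{eq:diff}
\dd\|w\|^2+\|w\|_1^2\dd t\le\chi\|w\|^2\dd t+C(\eta_n+\eta_{n'})\dd t+\dd Z,
\end{equation}
where $\chi=C(1+\|u^n\|_\sigma^2)(1+\|u^n\|_{1+\sigma}^2)$ and $Z$ is a local martingale.

Let $\tau_\lambda$ be the first time $t$ at which $\cN_\sigma(u^n;[0,t])+\cN_\sigma(u^{n'};[0,t])\ge\lambda$. Up to $\tau_\lambda\wedge T$, the integral of $\chi$ is at most $C_\lambda$, and that of $\eta_n+\eta_{n'}$ is at most $C_\lambda4^{-\sigma n}$. On $\{\tau_\lambda>0\}$ we also have $\|w(0)\|^2\le4^{-\sigma n}\lambda^2$. Multiply \eqref{eq:diff} by $\exp(-\int_0^t\chi)$, localize $Z$ and take expectations. For every stopping time $\tau\le\tau_\lambda\wedge T$ we get
\[
\E\,\one_{\{\tau_\lambda>0\}}\Big[\|w(\tau)\|^2+\int_0^\tau\|w\|_1^2\dd t\Big]\le C_\lambda4^{-\sigma n}.
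\]
Apply this with the first time at which the bracket reaches a given level, capped at $\tau_\lambda\wedge T$. Since $\P(\tau_\lambda\le T)\to0$ as $\lambda\to\infty$, uniformly in $n$ and $n'$, it follows that $(u^n)$ is Cauchy in probability in $C([0,T];H)\cap L^2(0,T;V)$.

Let $u$ be the limit. By (H3) and the first assertion of Lemma~\ref{lem:sub}, it satisfies the integrated form of \eqref{eq:spde}. Along a subsequence the convergence is almost sure, and then $\cN_s(u)\le\liminf\cN_s(u^n)$ by lower semicontinuity. By Fatou's lemma, for all $\lambda>0$ and every event $\Omega'$,
\begin{equation}\label{eq:fatou}
\P\big(\{\cN_s(u)>\lambda\}\cap\Omega'\big)\le\sup_n\P\big(\{\cN_s(u^n)>\lambda\}\cap\Omega'\big).
\end{equation}
In particular $\cN_\sigma(u)<\infty$ a.s. By \eqref{eq:sub1} and (H4), the It\^o formula applies in the triple $(H^{1+\sigma},H^\sigma,H^{\sigma-1})$, so $u$ is continuous in $H^\sigma$.

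The difference of two solutions satisfies \eqref{eq:diff} with $w(0)=0$ and without the terms $\eta_n,\eta_{n'}$. The same argument shows that it vanishes. This proves (1) for $s=\sigma$.

\smallskip
\textit{Step 2: The tail estimate for $s=\sigma$.}
Let $\kappa,\rho<1$. In this step $C$ denotes the constant in $\Xi$, which we will take large. We may assume $\lambda\ge2^C$, since otherwise the event in \eqref{eq:tail} is empty. Let $\ell$ be the largest integer with $C_12^{\sigma\ell}\le\lambda$. For large $C$ we have $2^{\sigma\ell}\ge\lambda^{1/2}$, hence $\ell\ge\max\{4,\log\lambda\}$ and
\[
\Gamma\ge\ell^{1-\kappa}\ge(\log\lambda)^{1-\kappa}.
\]
On $\{\Xi(u_0)\le\lambda\}$ we have $\|u_0\|\le(C^{-1}\log\lambda)^{1-\kappa}$ and $\|u_0\|_\sigma\le\lambda^{1/C}$. By \eqref{eq:n3}, with a constant $C'$ that does not depend on $C$,
\[
\cE(u_0)^{1/2}\le C'\big(C^{\kappa-1}+\lambda^{\frac1C-\frac18}\big).
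\]
So $\cE(u_0)+\Gamma^{-2}\le c_1$ on this event, if $C$ is large enough. Now \eqref{eq:ap2} gives \eqref{eq:tail} for each $u^n$, and \eqref{eq:fatou} gives it for $u$.

\smallskip
\textit{Step 3: The case $s=1$.}
Assume (H5) and write $v=u^n$. Then
\[
\dd\|v\|_1^2=\Big[-2\|v\|_2^2+2(F(v,v)+f(v),Lv)+\|\Pi_nB(v)\|_{\cL_2(U,V)}^2\Big]\dd t+\dd Z,
\]
with $\dd\langle Z\rangle\le C(1+\|v\|_1^4)\dd t$. We have $|(F(v,v),Lv)|\le K\|v\|_\sigma^{1+\beta}\|v\|_2^{2-\beta}$, and by interpolation
\[
\|v\|_1^4\le\|v\|_\sigma^{4/(2-\sigma)}\|v\|_2^{4(1-\sigma)/(2-\sigma)} .
\]
Both powers of $\|v\|_2$ are less than $2$. By Young's inequality there is a $k=k(\sigma,\beta)\ge1$ such that
\begin{equation}\label{eq:V}
\dd\|v\|_1^2+\|v\|_2^2\dd t\le C(1+\|v\|_\sigma)^{2k}\dd t+\dd Z-\tfrac12\dd\langle Z\rangle .
\end{equation}
By \eqref{eq:expmart}, for each $y\ge1$ we have, with probability at least $1-e^{-y}$,
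\begin{equation}\label{eq:V2}
\cN_1(u^n)\le C_2\big(\|u_0\|_1+\cN_\sigma(u^n)+y\big)^k .
\end{equation}
Hence the variables $\cN_1(u^n)$ are bounded in probability, and $\cN_1(u)<\infty$ a.s.\ by \eqref{eq:fatou}. By (H5), the It\^o formula applies in the triple $(H^2,V,H)$, so $u$ is continuous in $V$. This proves (1).

For (2), define $y$ by $\lambda=C_2(3y)^k$. Take the constant in $\Xi$ for $s=1$ sufficiently large. Then $\Xi(u_0)\le\lambda$ implies that $y\ge2$, that $\log y\ge c\log\lambda$, that $\|u_0\|_1\le y$, and that the quantity $\Xi(u_0)$ of Step 2 is at most $y$. By Step 2 at the level $y$ and by \eqref{eq:V2},
\[
\P\big(\cN_1(u^n)>\lambda\ge\Xi(u_0)\big)\le\exp\big(-c_1(\log y)^\gamma\big)+e^{-y}\le2\exp\big(-c(\log\lambda)^\gamma\big).
\]
We pass to $u$ by \eqref{eq:fatou}.

\smallskip
\textit{Step 4: Moments.}
By \eqref{eq:tail}, for $\lambda\ge2$,
\[
\P(\cN_s(u)>\lambda)\le\P(\Xi(u_0)>\lambda)+2\exp\big(-c(\log\lambda)^\gamma\big).
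\]
For $\lambda<2$ we have $\P(\Xi(u_0)>\lambda)=1$. If $\gamma>1$, integration against $p\lambda^{p-1}\dd\lambda$ gives \eqref{eq:moments}.
\end{proof}

\section{Applications}\label{sec:appl}

We apply the abstract results to
\begin{itemize}
\item the stochastic Navier--Stokes equations with the no-slip condition (Section~\ref{ss:ns}) and their long time behavior (Section~\ref{ss:long}),
\item the deterministic Navier--Stokes equations (Section~\ref{ss:det}),
\item rough domains and other hydrodynamical systems (Section~\ref{ss:other}),
\item critical and supercritical hyperdissipative equations in 3D (Section~\ref{ss:hyper}).
\end{itemize}
Sobolev spaces of functions are denoted by $W^{s,2}$, to distinguish them from the scale $H^s$.

\subsection{Stochastic Navier--Stokes equations in 2D with the no-slip condition}\label{ss:ns}

Consider
\begin{equation}\label{eq:ns}
\begin{gathered}
\dd u=\big[\nu\Delta u-(u\cdot\nabla)u-\nabla\pi+f\big]\dd t+B(u)\dd W,\\
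\operatorname{div}u=0,\qquad u|_{\partial\cO}=0,\qquad u(0)=u_0 .
\end{gathered}
\end{equation}
Let $H$ and $V$ be the closures of the divergence free test fields in $L^2(\cO;\R^2)$ and in $W^{1,2}(\cO;\R^2)$, with $\|v\|_V=\|\nabla v\|_{L^2}$.

\begin{assumptions}\label{ass:ns}
The domain $\cO\subset\R^2$ is bounded and of class $C^2$, $\nu>0$ and $f\in H$. The map $B:H\to\cL_2(U,H)$ is Lipschitz. For some $\rho\in[0,1)$ and all $v\in V$,
\[
\|B(v)\|_{\cL_2(U,H)}\le K(1+\|v\|^\rho),\qquad \|B(v)\|_{\cL_2(U,V)}\le K(1+\|v\|_V).
\]
\end{assumptions}

Additive noise $B\in\cL_2(U,V)$ satisfies this with $\rho=0$. A multiplicative example with $U=\R$ is $B(v)=(1+\|v\|^2)^{(\rho-1)/2}v$.

For every $\F_0$-measurable $u_0:\Omega\to H$, equation \eqref{eq:ns} has a unique variational solution. This is an adapted solution with paths in $C([0,T];H)\cap L^2(0,T;V)$ for all $T$. See \cite{CM} or \cite[Theorem~2.4]{GHV} for $u_0\in L^4(\Omega;H)$; the general case follows by localization.

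\begin{theorem}\label{thm:ns}
Suppose that Assumptions~\ref{ass:ns} hold and let $u_0\in V$ be deterministic. For every $T$ there are $C,c>0$ such that the variational solution of \eqref{eq:ns} satisfies
\[
\P\Big(\sup_{t\le T}\|\nabla u(t)\|_{L^2}+\|u\|_{L^2(0,T;W^{2,2})}>\lambda\Big)\le C\exp\big(-c(\log\lambda)^{2-2\rho}\big),\qquad\lambda\ge2 .
\]
If $\rho<\frac12$, then for every $p<\infty$
\[
\E\sup_{t\le T}\|\nabla u(t)\|_{L^2}^p+\E\Big(\int_0^T\|u(t)\|_{W^{2,2}}^2\dd t\Big)^{p/2}<\infty .
\]
The last estimate also holds for $\F_0$-measurable $u_0$ such that $\|u_0\|_V$ and $\exp\|u_0\|$ have moments of all orders.
\end{theorem}

\begin{proof}
After rescaling time, space and $u$, we may assume that $\nu=1$ and that the Stokes operator $L$ satisfies $L\ge1$. Then $H^1=V$. Let
\[
\langle F(u,v),w\rangle=-\int_\cO(u\cdot\nabla)v\cdot w\dd x .
\]
Condition (H1) follows by integration by parts. Ladyzhenskaya's inequality $\|v\|_{L^4}^2\le C\|v\|\|v\|_1$ gives \eqref{eq:lady}, hence (H2) with $\kappa=0$. Condition (H3) is assumed. Condition (H4) holds with $\sigma=\frac14$, because
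\[
\|B(v)\|_{\cL_2(U,H^{1/2})}^2\le\|B(v)\|_{\cL_2(U,H)}\|B(v)\|_{\cL_2(U,V)} .
\]
Since $\cO$ is of class $C^2$, we have $H^2\hookrightarrow W^{2,2}$, see \cite{CF}. By interpolation $H^s\hookrightarrow W^{s,2}$ for $0\le s\le2$. The Sobolev embedding gives
\[
\|F(v,v)\|\le\|v\|_{L^{8/3}}\|\nabla v\|_{L^8}\le C\|v\|_{1/4}\|v\|_{7/4}\le C\|v\|_{1/4}^{8/7}\|v\|_2^{6/7},
\]
which is (H5) with $\beta=\frac17$. So Theorem~\ref{thm:main} applies with $s=1$ and $\gamma=2-2\rho$. Its solution is a variational solution, and hence coincides with $u$.
\end{proof}

\subsection{Long time estimates and invariant measures}\label{ss:long}

The bounds are uniform for large times, and they do not need regular initial data.

\begin{corollary}\label{cor:long}
Suppose that Assumptions~\ref{ass:ns} hold. For every deterministic $u_0\in H$ there are $C,c>0$ such that
\[
\sup_{t\ge1}\P\big(\|u(t)\|_V>\lambda\big)\le C\exp\big(-c(\log\lambda)^{2-2\rho}\big),\qquad\lambda\ge2 .
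\]
Every invariant probability measure $\mu$ on $H$ satisfies the same bound for $\mu(\|v\|_V>\lambda)$. If $\rho<\frac12$, then $\int\|v\|_V^p\,\mu(\mathrm dv)<\infty$ for all $p<\infty$.
\end{corollary}

\begin{proof}
We rescale as before. Let $\theta>0$ be the length of time into which the rescaling turns one time unit.

\textit{Step 1: The energy.}
The process $Y=1+\|u\|^2$ has drift at most $C-Y$ and quadratic variation at most $CY^{1+\rho}\dd t$. Let $\Phi(v)=\exp(a(1+\|v\|^2)^{1-\rho})$. For small $a>0$, the drift of $\Phi(u)$ is at most
\[
a(1-\rho)\Phi(u)\big[C-(1-Ca)Y^{1-\rho}\big]\le C-\Phi(u).
\]
Hence $\E\Phi(u(t))\le e^{-t}\Phi(u_0)+C$. Applying invariance to $\min\{\Phi,N\}$ and letting first $t\to\infty$ and then $N\to\infty$, we also get $\int\Phi\dd\mu\le C$. So $\sup_t\E\Phi(u(t))<\infty$, both for deterministic $u_0$ and for $u_0$ with law $\mu$.

Next repeat Steps 1 and 3 in the proof of Theorem~\ref{thm:apriori} for $u$ itself, with $M=R^{-2}I$ and $\Gamma=R$. The nonlinear term now vanishes by (H1). For large $R$ we obtain
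\[
\P\big(\cN_0(u;[t,t+\theta])>2R,\ \|u(t)\|\le cR\big)\le\exp(-cR^{2-2\rho}).
\]
Together with the bound for $\E\Phi(u(t))$, this gives
\begin{equation}\label{eq:N0}
\sup_{t\ge0}\P\big(\cN_0(u;[t,t+\theta])>R\big)\le C\exp(-cR^{2-2\rho}).
\end{equation}

\textit{Step 2: Averaging over the starting time.}
Let $\Xi$ be as in Theorem~\ref{thm:main} for $s=1$ and $T=\theta$, and set $\Xi=\infty$ outside $V$. For $t'\in[t,t+\theta]$ apply \eqref{eq:tail} from time $t'$, with initial value $u(t')\one_{\{u(t')\in V\}}$. This gives
\begin{equation}\label{eq:restart}
\P\big(\|u(t+\theta)\|_1>\lambda\ge\Xi(u(t'))\big)\le2\exp\big(-c(\log\lambda)^{2-2\rho}\big).
\end{equation}
Suppose that $\cN_0(u;[t,t+\theta])\le c'\log\lambda$. Then $\|u(t')\|\le c'\log\lambda$ for all $t'$, and $\|u(t')\|_1\le(2/\theta)^{1/2}c'\log\lambda$ for a set of $t'$ of measure at least $\theta/2$. If $c'$ is small and $\lambda$ is large, then $\Xi(u(t'))\le\lambda$ on this set. Averaging \eqref{eq:restart} over $t'$ we find
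\[
\P\big(\|u(t+\theta)\|_1>\lambda\big)\le\P\big(\cN_0(u;[t,t+\theta])>c'\log\lambda\big)+4\exp\big(-c(\log\lambda)^{2-2\rho}\big).
\]
In view of \eqref{eq:N0}, this proves both tail bounds. The moment bound follows by integration.
\end{proof}

\subsection{Deterministic Navier--Stokes equations with the no-slip condition}\label{ss:det}

Let $B=0$, and let $G=\|f\|/\nu^2$, which is the Grashof number up to a factor depending on $\cO$. The classical estimate for the radius of the global attractor in $V$ grows like $\exp(CG^4)$, see \cite[Chapter~III]{Temam}. The ellipsoids give the following.

\begin{proposition}\label{prop:det}
Let $\cO\subset\R^2$ be a bounded $C^2$-domain. There is a $C=C(\cO)$ such that for all $\nu>0$, $f\in H$ and $u_0\in V$, the solution of \eqref{eq:ns} with $B=0$ satisfies
\[
\sup_{t\ge0}\|u(t)\|_V\le\nu\Big(2+\frac{\|u_0\|_V}\nu\Big)^C\exp\Big(C\frac{\|u_0\|}\nu+CG\Big).
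\]
Every point $v$ of the global attractor satisfies $\|v\|_V\le\nu\exp(C(1+G))$.
\end{proposition}

\begin{proof}
By scaling we may assume $\nu=1$ and $L\ge1$. We use Proposition~\ref{prop:flux} and Lemma~\ref{lem:norms} with $\sigma=\frac14$ and $\kappa=0$, so that $\Gamma=\ell+1$. Their constants depend only on $\cO$. As long as $\cE(u^n)\le1$, we have by \eqref{eq:n4}
\[
\frac{\dd}{\dd t}\cE\le-\tfrac32\cD+C\ell^{-1}\|f\|\cD^{1/2}\le-\cE+C\ell^{-2}\|f\|^2 .
\]
Choose $\ell$ to be a large multiple of $\|f\|+\|u_0\|+\log(2+\|u_0\|_1)$, rounded up. Then the last term is at most $\frac12$, and $\cE(u_0)\le\frac12$ by \eqref{eq:n3}. So $\cE(u^n(t))\le\frac12$ for all $t\ge0$, and $\|u^n(t)\|_\sigma\le C2^{\sigma\ell}$ by \eqref{eq:n2}. As in \eqref{eq:V},
\[
\frac{\dd}{\dd t}\|u^n\|_1^2+\|u^n\|_1^2\le C\big(1+\|u^n\|_\sigma\big)^{2k}+C\|f\|^2 .
\]
Integrating and letting $n\to\infty$ proves the first estimate.

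A point of the attractor lies on a complete trajectory that is bounded in $H$. Since $\frac{\dd}{\dd t}\|u\|^2+\|u\|_1^2\le\|f\|^2$, there is an earlier time at which $\|u\|_1\le1+\|f\|$. Apply the first estimate from that time.
\end{proof}

\subsection{Rough domains and other hydrodynamical systems}\label{ss:other}

The regularity of $\partial\cO$ was used only for (H5). On an arbitrary open set $\cO\subset\R^2$, bounded or not, let $L$ be the Stokes operator plus the identity, and add $u$ to $f(u)$. Then \eqref{eq:lady} still holds, and Theorem~\ref{thm:main} applies with $s=\sigma$ and $\kappa=0$ to every noise satisfying (H3) and (H4).

The same is true for the hydrodynamical type systems of Chueshov and Millet \cite{CM}, whose structural assumptions imply (H1) and \eqref{eq:lady}. This class includes the two-dimensional magnetohydrodynamic, B\'enard and magnetic B\'enard equations. For all of them, if $\rho<\frac12$ and $u_0\in H^\sigma$ is deterministic, then $\cN_\sigma(u)$ has moments of every order.

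\subsection{Hyperdissipative Navier--Stokes equations in 3D}\label{ss:hyper}

Let $H$ be the space of divergence free fields with mean zero in $L^2(\mathbb T^3;\R^3)$. Let $L$ be the Fourier multiplier with symbol
\[
\frac{|\xi|^{5/2}}{(1+\log|\xi|)^\kappa},\qquad \xi\in\mathbb Z^3\setminus\{0\},
\]
and consider
\begin{equation}\label{eq:hyper}
\dd u=\big[-Lu-(u\cdot\nabla)u-\nabla\pi+f(u)\big]\dd t+B(u)\dd W,\qquad\operatorname{div}u=0 .
\end{equation}
The equation is critical for $\kappa=0$ and supercritical for $\kappa>0$. Without noise and forcing, global regularity was proved by Tao \cite{Tao09} for $\kappa\le\frac12$ and in \cite{BMR} for $\kappa\le1$. Theorem~\ref{thm:main} gives another proof of the latter range for $H^1$-data and extends it to stochastic equations.

\begin{proposition}\label{prop:hyper}
Let $0\le\kappa\le1$. Suppose that $f$ and $B$ satisfy {\rm(H3)}, {\rm(H4)} with $\sigma=\frac14$, and the bound for $B$ in {\rm(H5)}. Then for every $u_0\in V$ and every $T$, equation \eqref{eq:hyper} has a unique solution, and its paths lie in $C([0,T];V)\cap L^2(0,T;H^2)$. If $(1-\kappa)(1-\rho)>\frac12$, then $\E\,\cN_1(u)^p<\infty$ for all $p<\infty$.
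\end{proposition}

\begin{proof}
Define $F$ as in Section~\ref{ss:ns}, so that (H1) holds. By H\"older's inequality with the exponents $\frac{24}7,\frac{12}5,\frac{24}7$ and the Sobolev embedding,
\[
|\langle F(u,v),w\rangle|\le C\|u\|_{W^{5/8,2}}\|v\|_{W^{5/4,2}}\|w\|_{W^{5/8,2}} .
\]
The frequencies in $P_jH$ satisfy $|\xi|^{5/4}\le C2^j(1+j)^{\kappa/2}$, and (H2) follows. Moreover, $H^{s+1/20}\hookrightarrow W^{5s/4,2}$ for $0\le s\le 2$. Hence
\[
\|F(v,v)\|\le\|v\|_{L^4}\|\nabla v\|_{L^4}\le C\|v\|_{W^{3/4,2}}\|v\|_{W^{7/4,2}}\le C\|v\|_{13/20}\|v\|_{29/20}.
\]
Interpolation between $H^{1/4}$ and $H^2$ bounds the right-hand side by $C\|v\|_{1/4}^{38/35}\|v\|_2^{32/35}$. This is (H5) with $\beta=\frac3{35}$, and Theorem~\ref{thm:main} applies with $s=1$.
\end{proof}

\end{document}
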